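\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bc}{\mathbb C}
\newcommand{\ba}{\mathbb A}
\newcommand{\bp}{\mathbb P}
\newcommand{\ql}{\bar{\mathbb Q}_l}
\newcommand{\co}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Kb}{\bar K}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Invariant cycles with coefficients]{On the local theorem of invariant cycles for sheaves of geometric origin}
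\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be an $l$-adic perverse sheaf of geometric origin on a variety $Y$ over a $p$-adic field. The weight-monodromy conjecture predicts an inequality for the lowest compactly supported cohomology group of $\F$ on each affine scheme smooth over $Y$. We prove this inequality up to an additive constant which depends only on $\F$. In particular the error does not grow with the dimension, and no assumption is made on the reduction or on $p$. The proof combines Scholze's theorem on complete intersections with exterior powers for the convolution product on an abelian variety. We do not prove that the error vanishes, which would imply the conjecture itself.
\end{abstract}

\subjclass[2020]{Primary 14F20, 14G20; Secondary 11G25, 11G40}
\maketitle

\section{Introduction}

In \cite[\S 10]{fm} Flach and Morin compared the Zeta-function of a regular arithmetic scheme with the Hasse-Weil L-functions of its generic fibre. At a prime of bad reduction this comparison rests on the local theorem of invariant cycles, which amounts to an upper bound for the Frobenius weights on inertia invariants. Their application at $s=0$ only involves the lowest weights, and these they treat unconditionally. The general bound is part of Deligne's weight-monodromy conjecture, which we recall in a form adapted to inequalities.

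Let $K/\bq_p$ be a finite extension and $l\neq p$ a prime. An $l$-adic representation $M$ of $G_K$ has a monodromy operator $N$ which lowers Frobenius weights by $2$. It has a basis consisting of \emph{strings} $v,Nv,\dots,N^kv$, where $v$ has some weight $a$ and $N^{k+1}v=0$. We call $a-k$ the \emph{centre} of the string, and we denote by $c(M)$ the largest centre occurring in $M$. The following statements are expected. All cohomology groups are taken over $\Kb$.
\begin{itemize}
\item[a)] If $X$ is smooth and projective over $K$, every string in $H^i(X,\ql)$ has centre $i$.
\item[b)] Let $\F$ be a perverse sheaf of geometric origin and of motivic weight $w$ on a variety $Y$. If $f:U\to Y$ is smooth of relative dimension $e$ and $U$ is affine, then
\[ c\bigl(H^e_c(U,f^*\F)\bigr)\leq e+w.\]
\item[c)] In the situation of b), the inertia invariants of $H^e_c(U,f^*\F)$ have weights $\leq e+w$.
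\end{itemize}
Statement a) is the weight-monodromy conjecture. By duality it is equivalent to the case $U=Y=\Spec(K)$ of b). Statement c), the invariant cycle bound, follows from b).

In equal characteristic a) is due to Deligne \cite{weilii}. Over $K$ it is known for surfaces \cite{rz}, for complete intersections in toric varieties by a theorem of Scholze \cite{scholze}, and for further special classes such as $p$-adically uniformized varieties \cite{ito} and hyper-K\"ahler varieties \cite{itozou}. Versions with coefficients have been studied by Hansen and Zavyalov \cite{hz} and by Esnault and Kerz \cite{ek}. For an arbitrary smooth projective variety the weight spectral sequence only bounds the weights on $H^i$ by $2i$. For the inertia invariants this can be lowered by a constant (see \cite{yamamura}). Bounds of this kind miss b) and c) by an error which grows linearly with $e$.

The purpose of this article is to prove b) and c) for every sheaf of geometric origin (Definition \ref{geom}), with an error which is independent of $U$ and of $e$.

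\begin{theorem}\label{main}
Let $Y$ be a quasi-projective variety over $K$.
\begin{itemize}
\item[i)] For every perverse sheaf $\F$ of geometric origin on $Y$ there is a constant $C$ with the following property. If $K'/K$ is finite, $f:U\to Y_{K'}$ is smooth of relative dimension $e$ and $U$ is affine, then
\[ c\bigl(H^e_c(U,f^*\F)\bigr)\leq e+C.\]
In particular the inertia invariants of this group have weights $\leq e+C$.
\item[ii)] Assume that $Y$ is projective, and let $X\to Y$ be a morphism with $X$ smooth, projective and connected. There is a constant $C$ with the following property. Let $T\to Y_{K'}$ be any smooth projective morphism with $T$ connected, and let $D\subset T$ be an ample effective Cartier divisor whose inverse image $D_X$ in $T_X=T\times_YX$ is a smooth divisor. Then for every $i$ all strings in
\[ V^i=\coker\bigl(H^i(T_X,\ql)\to H^i(D_X,\ql)\bigr)\]
have their centres in $[i-C,i+C]$. In particular the local L-factor of $V^i$ has no pole with $\Re(s)>(i+C)/2$.
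\end{itemize}
\end{theorem}

Part i) applies for example to the intersection complex of any singular variety. In part ii) the divisor $D_X$ is in general not ample, and the dimension of $T$ is arbitrary.

This falls short of the weight-monodromy conjecture. We obtain the expected constant $C=w$ when $\F$ is the constant perverse sheaf on a smooth variety (Proposition \ref{affine}), but not in general. We also show that a bound as in i) for the next group $H^{e+1}_c$, even with constant coefficients, would imply a) for all $X$ (Proposition \ref{next}).

The difficulty in i) is that an upper bound for $c(M)$ passes to subobjects and extensions, but not to quotients. A quotient of a long string has its centre far above that of the string, and the strings may grow with $e$. On the other hand a sheaf of geometric origin is presented to us only as a subquotient of sheaves which we can control. For an exact sequence of representations $0\to W\to E\to V\to 0$ with $\dim W=r$, the embedding
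\[ \det W\otimes V\hookrightarrow \Lambda^{r+1}E\]
turns a quotient into a subobject. This device is familiar from the theory of algebraic groups, where it goes back to Chevalley. We apply it once, to the sheaves themselves, with convolution on an abelian variety as the tensor product. The loss is then the same for all $U$.

The article is organized as follows. Section \ref{prel} contains the formal properties of the invariant $c$. In section \ref{const} we deduce the case of constant coefficients from Scholze's theorem. Section \ref{conv} is the central part and contains the passage to quotients. It uses the convolution formalism of Kr\"amer and Weissauer \cite{kw}, whose analogue for tori is due to Gabber and Loeser \cite{gl}. Theorem \ref{main} is proved in section \ref{proof}, and section \ref{rems} discusses its distance from the full conjecture.

\section{Preliminaries}\label{prel}

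A variety is a separated scheme of finite type over a finite extension of $K$. Sheaves have coefficients in $\ql$ and all functors on sheaves are derived. We fix an isomorphism $\ql\cong\bc$. We shall often use Artin's theorem \cite[4.1.1, 4.1.2]{bbd}: for an affine morphism $g$, the functor $g_!$ is left exact and the functor $g_*$ is right exact for the perverse $t$-structure.

\subsection{Representations}
Let $M$ be a continuous finite dimensional representation of $G_K$. Let $q$ be the cardinality of the residue field and choose a lift of the geometric Frobenius. For $a\in\mathbb R$ let $M_a$ be the sum of its generalized eigenspaces for the eigenvalues of absolute value $q^{a/2}$. The functor $M\mapsto M_a$ is exact, and $NM_a\subseteq M_{a-2}$. As a graded $\ql[N]$-module, $M$ is therefore a direct sum of strings. Their lengths and centres only depend on the Weil-Deligne representation of $M$, and they do not change under finite extensions of $K$. We set $c(0)=-\infty$.

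\begin{lemma}\label{reps}
\begin{itemize}
\item[a)] If $0\to M'\to M\to M''$ is exact, then
\[ c(M')\leq c(M)\leq\max\bigl(c(M'),c(M'')\bigr).\]
\item[b)] One has $c(M\otimes M')=c(M)+c(M')$, and the centres of $M^\vee$ are the negatives of the centres of $M$.
\item[c)] The inertia invariants of $M$ have weights $\leq c(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that $c(M)\leq c$ if and only if
\begin{equation}\label{inj}
N^j \text{ is injective on } M_a \text{ for all } j\geq 0 \text{ and all } a>c+j-1.
\end{equation}
It suffices to check this for one string $v,\dots,N^kv$, with centre $c'$. The vector $N^iv$ has weight $c'+k-2i$, and the smallest power of $N$ which kills it has exponent $k-i+1$. Hence (\ref{inj}) says that $c'+k-2i\leq c+k-i$ for $0\leq i\leq k$, i.e. that $c'\leq c$. Condition (\ref{inj}) is inherited by subobjects and by extensions, which gives a).

Part b) follows from the Clebsch-Gordan formula and the obvious description of the dual of a string. The inertia invariants lie in $\ker N$, which is spanned by the last vectors of the strings. This gives c).
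\end{proof}

For an interpretation of the condition that all centres coincide as a semistability condition, see \cite{echter}.

\subsection{Bounded sheaves}
A \emph{test morphism} for $Y$ is a smooth morphism $f:U\to Y_{K'}$ of some pure relative dimension $e$, where $K'/K$ is finite and $U$ is affine. If $\F\in\pD^{\geq 0}(Y)$ then $f^*\F[e]\in\pD^{\geq0}(U)$, so that
\begin{equation}\label{artin}
H^i_c(U,f^*\F)=0\quad\text{for } i<e.
\end{equation}

\begin{definition}
For $\F\in\pD^{\geq0}(Y)$ we set
\[ c(\F)=\sup_f\ \bigl(c(H^e_c(U,f^*\F))-e\bigr),\]
where $f$ runs over all test morphisms. We call $\F$ \emph{bounded} if $c(\F)<\infty$.
\end{definition}

The quantity $c(\F)$ is unchanged by finite extensions of $K$, and we make such extensions freely.

\begin{lemma}\label{formal}
\begin{itemize}
\item[a)] One has $c(\F)=c(\pH^0\F)$.
\item[b)] Subobjects and extensions of bounded perverse sheaves are bounded. If $\F$ is bounded, so is $\F\otimes M$ for every representation $M$ of $G_K$.
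\item[c)] If $g$ is affine then $c(g_!\F)\leq c(\F)$. Equality holds if $g$ is a closed immersion of affine varieties.
\item[d)] If $g$ is smooth of relative dimension $r$ then $c(g^*\F[r])\leq c(\F)+r$.
\item[e)] If $g$ is a $\mathbb G_m$-torsor, $\F$ is perverse and $g^*\F[1]$ is bounded, then $\F$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) follows from (\ref{artin}). The same vanishing shows that $H^e_c(U,f^*-)$ is left exact on perverse sheaves, so b) follows from Lemma \ref{reps}.

The base change of a test morphism along an affine morphism is a test morphism. Proper base change then gives the inequality in c). A smooth algebra over a quotient of a ring $R$ lifts to a smooth $R$-algebra (\cite{arabia}, \cite[Tag 07M8]{stacks}). Hence for a closed immersion of affine varieties every test morphism of the source arises by base change, and equality holds.

For d) compose a test morphism with $g$. In the situation of e) the triangle
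\[ \F\to g_!g^*\F[1]\to\F(-1)[-1]\to\]
shows that $\F=\pH^0(g_!g^*\F[1])$. Since $g$ is affine we conclude by a) and c).
\end{proof}

\subsection{Sheaves of geometric origin}

\begin{definition}\label{geom}
A perverse sheaf $\F$ on $Y$ is \emph{of geometric origin} if each simple constituent of $\F_{\Kb}$ is a constituent of $\pH^i(h_*\ql)$ for some $i$ and some projective morphism $h:X\to Y_{\Kb}$ with $X$ smooth.
\end{definition}

The sheaves $\pH^i(h_*\ql)$ are geometrically semisimple by the decomposition theorem \cite[6.2.5]{bbd}. So is every simple perverse sheaf on $Y$. Indeed it is the intermediate extension of an irreducible local system, and the geometric fundamental group is normal in the arithmetic one.

\begin{lemma}\label{descent}
Let $\F$ be a perverse sheaf on $Y$. Assume that each simple constituent of $\F_{\Kb}$ occurs in $\cH_{\Kb}$ for some bounded and geometrically semisimple perverse sheaf $\cH$, defined over a finite extension of $K$. Then $\F$ is bounded.
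\end{lemma}

\begin{proof}
After enlarging $K$ and taking a direct sum, we may assume that one sheaf $\cH$ on $Y$ serves for all constituents. By Lemma \ref{formal} b) we may also assume that $\F$ is simple. Both sheaves are then geometrically semisimple, so the representation $M=\Hom(\F_{\Kb},\cH_{\Kb})$ is nonzero. The tautological map $\F_{\Kb}\to\cH_{\Kb}\otimes M^\vee$ is nonzero and $G_K$-invariant. It descends to $Y$ because perverse sheaves have no negative Ext-groups. As $\F$ is simple the descended map is injective, and Lemma \ref{formal} b) applies.
\end{proof}

\begin{definition}
A perverse sheaf on $Y$ is \emph{standard} if it is of the form $\pH^0(g_!\ql[n])$ for a morphism $g:Z\to Y$, where $Z$ is smooth and affine of pure dimension $n$.
\end{definition}

The following is a weak form of Beilinson's basic lemma \cite{beilinson}.

\begin{lemma}\label{basic}
Let $Y$ be affine and let $h:X\to Y$ be projective with $X$ smooth. Then over $\Kb$ every simple constituent of $\pH^i(h_*\ql)$ is a constituent of a standard sheaf.
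\end{lemma}

\begin{proof}
We may assume that $X$ is connected, and we use induction on $n=\dim X$. Embed $X$ into $\bp^m\times Y$, and let $X'\subset X$ be the inverse image of a general hyperplane of $\bp^m$. Then $X'$ is a smooth divisor, possibly empty, and $Z=X\setminus X'$ is affine. Let $h'$ and $g$ be the restrictions of $h$ to $X'$ and $Z$. Over $\Kb$ we have triangles
\[ g_!\ql[n]\to h_*\ql[n]\to h'_*\ql[n]\to\ ,\qquad
h'_*\ql[n-2]\to h_*\ql[n]\to g_*\ql[n]\to\ ,\]
with $g_!\ql[n]\in\pD^{\geq0}$ and $g_*\ql[n]\in\pD^{\leq0}$. The first triangle and the induction hypothesis give the claim for $\pH^i(h_*\ql[n])$ with $i\leq0$. The second gives it for $i>0$.
\end{proof}

\section{Constant coefficients}\label{const}

We shall use the following theorem of Scholze \cite[Thm. 9.6]{scholze}: statement a) of the introduction holds for every geometrically connected, smooth and proper variety over $K$ which is a set-theoretic complete intersection in a smooth projective toric variety. We only need it in products of projective spaces. The aim of this section is to deduce

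\begin{prop}\label{affine}
If $U$ is smooth and affine of pure dimension $n$, then
\[ c\bigl(H^n_c(U,\ql)\bigr)\leq n.\]
Consequently $c(\ql[\dim Z])\leq\dim Z$ on every smooth variety $Z$ of pure dimension, and every standard sheaf is bounded.
\end{prop}

\subsection{A finite cover}
The first step in the next proof is the well known finite form of the splitting principle.

\begin{lemma}\label{cover}
Let $U$ be smooth and affine of pure dimension $n$. There exist a product of projective spaces $P$, of dimension $n+r$ say, and sections $s_0,\dots,s_r$ of very ample line bundles on $P$, such that the scheme
\[ U'=\{s_1=\dots=s_r=0,\ s_0\neq0\}\subset P\]
is smooth of pure dimension $n$ and admits a finite surjective morphism to $U$.
\end{lemma}

\begin{proof}
Let $F\to U$ be the bundle of complete flags in the tangent bundle of $U$. The class of $T_F$ in $K_0(F)$ is a sum of classes of line bundles. Embed $F$ into a projective space. The forms of degree $m$ which vanish on a given variety of positive dimension have codimension $\geq m+1$. Hence for $m>n$ a general hypersurface of degree $m$ contains no positive dimensional component of a geometric fibre of $F\to U$. The same applies to the resulting hypersurface section of $F$. Cutting repeatedly and using Bertini's theorem, we obtain a smooth $U'\subset F$ of pure dimension $n$ which is finite and surjective over $U$. It is affine, and its normal bundle in $F$ is a sum of line bundles. Therefore
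\[ [T_{U'}]=\sum_{i=1}^k a_i[L_i]\in K_0(U')\]
with integers $a_i$ and line bundles $L_i$. Adding one more line bundle with coefficient $0$, we may assume that $L_1\otimes\dots\otimes L_k$ is trivial.

Choose a closed immersion $U'\to\ba^{m_0}$ with $m_0\geq k$. Choose morphisms $U'\to\bp^{m_i}$ with $m_i\geq \max(a_i,1)$ under which $\co(1)$ pulls back to $L_i$. Set $P'=\prod_{i\geq1}\bp^{m_i}$ and $P=\bp^{m_0}\times P'$. Then $U'$ is closed in $\ba^{m_0}\times P'$. By the Euler sequence its normal bundle has the same class in $K_0(U')$ as
\[ \co^{\oplus(m_0-k)}\oplus\bigoplus_i L_i^{\oplus(m_i+1-a_i)}.\]
Since $U'$ is affine, the two bundles are stably isomorphic. Increasing $m_0$ adds trivial summands to both. We may thus assume that the normal bundle is the restriction of $N_1\oplus\dots\oplus N_r$, where the $N_j$ are line bundles on $P$.

The bundle $\co(a,\dots,a)$ of $P'$ is trivial on $U'$. For large $a$ a trivializing section extends to $\ba^{m_0}\times P'$ by Serre's theorem. Multiplying by a high power of the equation of the hyperplane at infinity of $\bp^{m_0}$, we get a section $\sigma$ of an ample line bundle on $P$ with
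\[ U'\subset W:=\{\sigma\neq0\}\subset\ba^{m_0}\times P'.\]
The scheme $W$ is affine. Let $I$ be the ideal of $U'$ in $W$. The isomorphism of $\bigoplus N_j^\vee|_{U'}$ with $I/I^2$ lifts to a map $\bigoplus N_j^\vee|_W\to I$, which is given by sections $f_j\in\Gamma(W,N_j)$. By Nakayama's lemma there is a function $g\in1+I$ such that this map is surjective where $g\neq0$. For large $b$ the sections $s_0=g\sigma^b$ and $s_j=f_j\sigma^b$ extend to sections of very ample line bundles on $P$, and $s_0$ vanishes outside $W$. They have the required properties.
\end{proof}

\subsection{Specialization}
The next lemma is a variant of Kisin's local constancy theorem \cite{kisin}.

\begin{lemma}\label{local}
Let $j:S^\circ\to S$ be a dense open subscheme of a smooth curve over $K$, let $s\in S(K)$, and let $L$ be a lisse $\bq_l$-sheaf on $S^\circ$. There are a finite extension $K'/K$ and a point $t\in S^\circ(K')$ such that $(R^0j_*L)_{\bar s}$ is isomorphic to a $G_{K'}$-subrepresentation of $L_{\bar t}$.
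\end{lemma}

\begin{proof}
Passing to a finite cover of $S$ can only enlarge the space of inertia invariants at $s$. After enlarging $K$ we may therefore assume that $L$ has a lattice which is constant modulo $l$, so that its monodromy group is pro-$l$. We may also assume that $S$ is proper.

Choose a regular proper model of $S$ over $\co_K$ in which the closure of $s$ does not meet the closure of any other point of $S\setminus S^\circ$. The closure of $s$ is a section, so the model is smooth along it. The completed local ring at its closed point is $R=\co_K[[z]]$, where $z=0$ defines $s$. If $\varpi$ is a uniformizer of $K$, then $L$ gives a lisse sheaf on $\Spec R[1/\varpi z]$, which is tamely ramified. By Abhyankar's lemma \cite[XIII 5.3]{sga1} every tame cover of this scheme is dominated by one obtained from an unramified extension of $K$ and roots of $\varpi$ and $z$. Hence the inertia group $I_z$ along $z=0$ is normal in the tame fundamental group, and the structure map identifies the quotient with the tame quotient of $G_K$. The subsheaf $L^{I_z}$ is therefore the pull-back of a representation of $G_K$, and this representation is $(R^0j_*L)_{\bar s}$. We take for $t$ the point $z=\varpi$.
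\end{proof}

\begin{proof}[Proof of Proposition \ref{affine}]
The case $n=0$ is clear. The case $n=1$ follows from that of $U\times U$ by the K\"unneth formula and Lemma \ref{reps} b). So let $n\geq2$, and let $U'$ be as in Lemma \ref{cover}. The morphism $U'\to U$ is finite and flat, so $H^n_c(U)$ is a direct summand of $H^n_c(U')$. It suffices to treat $U'$.

Choose general sections $u_0,\dots,u_r$ of the same line bundles as $s_0,\dots,s_r$, and put $s_j(t)=(1-t)s_j+tu_j$. Set
\[ X_t=\{s_1(t)=\dots=s_r(t)=0\},\qquad D_t=X_t\cap\{s_0(t)=0\}.\]
For all but finitely many $t$ these are smooth complete intersections of dimensions $n$ and $n-1$. They are geometrically connected since $n\geq2$. Let $S\subset\ba^1$ be the open set consisting of these values of $t$ and of $t=0$. The schemes $X_t\setminus D_t$ form a family $\pi:Z\to S$ with fibre $U'$ at $0$. The scheme $Z$ is affine, and $\pi$ is smooth of relative dimension $n$ by the Jacobian criterion.

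By Artin's theorem $R^i\pi_!\bq_l=0$ for $i<n$. For $\mathcal R=R^n\pi_!\bq_l$ we therefore have
\[ H^0_c(S,\mathcal R)=H^n_c(Z,\bq_l)=0,\]
since $Z$ is smooth and affine of dimension $n+1$. Thus $\mathcal R$ has no sections with finite support. It embeds into $R^0j_*j^*\mathcal R$, where $j:S^\circ\to S$ is a dense open subset not containing $0$ on which $\mathcal R$ is lisse. After a finite extension of $K$, Lemma \ref{local} gives an injection of representations
\[ H^n_c(U')\hookrightarrow H^n_c(X_t\setminus D_t)\]
for some $t\in S^\circ(K)$. Now consider the exact sequence
\[ 0\to H^{n-1}(D_t)/H^{n-1}(X_t)\to H^n_c(X_t\setminus D_t)\to H^n(X_t).\]
By the hard Lefschetz theorem the first term is a direct summand of $H^{n-1}(D_t)$. By Scholze's theorem all its centres are $n-1$, and all centres of the last term are $n$. Lemma \ref{reps} a) gives $c(H^n_c(U'))\leq n$.

The second assertion follows by applying the first to the sources of the test morphisms for $Z$. The third then follows from Lemma \ref{formal} a) and c), because a morphism from an affine variety to a variety is affine.
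\end{proof}

\section{Convolution and the passage to quotients}\label{conv}

\subsection{Flat objects}
Let $A$ be an abelian variety with addition $a:A\times A\to A$. The convolution $P*Q=a_*(P\boxtimes Q)$ makes $D^b_c(A,\ql)$ into a symmetric monoidal category whose unit is the skyscraper sheaf $\delta_0$. The functor $R\Gamma(A_{\Kb},-)$ is symmetric monoidal. We write $\chi(P)$ for the Euler characteristic of $R\Gamma(A_{\Kb},P)$.

We use the following three facts over $\Kb$. They are stated in the references for complex abelian varieties, and they apply here after choosing an isomorphism $\Kb\cong\bc$.
\begin{itemize}
\item[(A)] The category $D^b_c(A_{\Kb},\ql)$ is rigid, with $P^\vee=[-1]^*\mathbb DP$ (see \cite{kw}).
\item[(B)] A perverse sheaf $P$ satisfies $\chi(P)\geq0$ (Franecki and Kapranov \cite[Cor. 1.4]{fk}).
\item[(C)] A simple perverse sheaf $P$ with $\chi(P)=1$ is a skyscraper sheaf of rank one (\cite[Prop. 10.1]{kw}).
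\end{itemize}

\begin{definition}
An object $P$ of $D^b_c(A_{\Kb},\ql)$ is \emph{flat} if the functor $P*-$ is exact for the perverse $t$-structure.
\end{definition}

A flat object is perverse, since $P=P*\delta_0$. Convolutions and direct summands of flat objects are flat. So are their duals, since $P^\vee*Q=(P*Q^\vee)^\vee$.

\begin{lemma}\label{flat}
Let $P$ be flat. If $\chi(P)=0$ then $P=0$. If $\chi(P)=1$ then $P$ is a skyscraper sheaf of rank one.
\end{lemma}

\begin{proof}
If $P\neq0$, the coevaluation $\delta_0\to P*P^\vee$ is a nonzero map of perverse sheaves. It is injective because $\delta_0$ is simple. Applying (B) to its cokernel we find $\chi(P)^2\geq1$. This proves the first claim.

The composite $\delta_0\to P*P^\vee\to\delta_0$ of coevaluation and evaluation is multiplication by $\chi(P)$, as one sees by applying $R\Gamma$. If $\chi(P)=1$ we get $P*P^\vee=\delta_0\oplus Q$, where $Q$ is flat and $\chi(Q)=0$. By the first claim $Q=0$. Hence $P*-$ is an autoequivalence of the category of perverse sheaves, with inverse $P^\vee*-$. It follows that $P=P*\delta_0$ is simple, and we conclude by (C).
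\end{proof}

For $k\geq0$ let $\Lambda^kP$ be the direct summand of $P^{*k}$ cut out by the idempotent
\[ \epsilon_k=\frac1{k!}\sum_{\sigma\in S_k}\mathrm{sgn}(\sigma)\,\sigma.\]

\begin{corollary}\label{det}
Let $j:A^\circ\to A$ be an affine open subscheme, and let $\K$ be a perverse sheaf on $A^\circ$ such that $j_!\K\to j_*\K$ is an isomorphism. Set $r=\dim H^0(A,j_!\K)$. Then $\Lambda^{r+1}(j_!\K)=0$, and $\Lambda^r(j_!\K)$ is a skyscraper sheaf of rank one.
\end{corollary}

\begin{proof}
The statement can be checked over $\Kb$. The addition $a^\circ:A^\circ\times A\to A$ is isomorphic to the second projection, hence is affine. For every $Q$ we have
\[ a^\circ_!(\K\boxtimes Q)=j_!\K*Q=j_*\K*Q=a^\circ_*(\K\boxtimes Q).\]
By Artin's theorem $j_!\K$ is flat. For the same reason $R\Gamma(A,j_!\K)$ is concentrated in degree $0$. Hence $\Lambda^k(j_!\K)$ is flat with Euler characteristic $\binom rk$, and Lemma \ref{flat} applies.
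\end{proof}

\subsection{Quotients of standard sheaves}

\begin{prop}\label{quot}
Let $j:A^\circ\to A$ be the complement of an ample effective divisor. Then every perverse quotient of a standard sheaf on $A^\circ$ is bounded.
\end{prop}

\begin{proof}
Let $0\to\K\to\G\to\F\to0$ be an exact sequence of perverse sheaves on $A^\circ$, with $\G$ standard.

\medskip
\textbf{(i) Reduction to the case $j_!\K=j_*\K$.}
Let the divisor be the zero locus of a section $s$ of a line bundle $\mathcal M$. Trivialize $\mathcal M$ on a finite open cover of $A$, so that $s$ becomes a function on each member. On the nearby cycles of $\K$ along these functions the geometric monodromy has only finitely many eigenvalues. Choose an odd prime $m$ such that no primitive $m$-th root of unity is among them, and enlarge $K$ so that it contains the $m$-th roots of unity.

Since $m$ is odd, the line bundle
\[ [m]^*\mathcal M\cong\mathcal M^{m(m+1)/2}\otimes[-1]^*\mathcal M^{m(m-1)/2}\]
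is an $m$-th power. Let $j_1:A_1^\circ=[m]^{-1}A^\circ\to A$ be the inclusion. The equation $y^m=[m]^*s$ defines a $\mu_m$-torsor $\tau:B\to A_1^\circ$. Let $\mathcal L\subset\tau_*\ql$ be the rank one summand belonging to a nontrivial character. For a perverse sheaf $\cH$ on $A^\circ$ set $\cH_1=[m]^*\cH\otimes\mathcal L$.

The morphism $[m]$ is \'etale, and \'etale locally on $A$ the sheaf $\mathcal L$ is a Kummer sheaf of order $m$ in a local equation of the boundary. The restriction of $j_{1*}\K_1$ to the boundary is thus locally the cohomology of the geometric inertia group acting on the nearby cycles of $\K$, twisted by a character of order $m$. It vanishes by the choice of $m$. Hence $j_{1!}\K_1=j_{1*}\K_1$.

Let $\rho=[m]\circ\tau:B\to A^\circ$, which is finite and \'etale. The sheaf $\G_1$ is a direct summand of $\tau_*\rho^*\G$, and the latter is standard by base change. Moreover $\F$ is a direct summand of $\rho_*\rho^*\F=\rho_*\tau^*\F_1$. By Lemma \ref{formal}, $\F$ is bounded if $\F_1$ is.

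Changing notation, we may assume from now on that $j_!\K=j_*\K$, and that $\G$ is a direct summand of $\pH^0(g_!\ql[n])$ for some $g:Z\to A^\circ$ with $Z$ smooth and affine of pure dimension $n$.

\medskip
\textbf{(ii) Convolution powers of $j_!\G$ are bounded.}
Put $W=j_!\K$, $E=j_!\G$ and $V=j_!\F$. As $j$ is an affine open immersion,
\[ 0\to W\to E\to V\to0\]
is an exact sequence of perverse sheaves on $A$. The addition $(A^\circ)^k\to A$ is affine. Hence every convolution product whose factors are among $W$, $E$ and $V$ lies in $\pD^{\geq0}(A)$.

Let $g_k:Z^k\to A$ be the composite of $g^k$ with the addition. By the K\"unneth formula and left exactness, $\pH^0(E^{*k})$ is a direct summand of $\pH^0(g_{k!}\ql[kn])$. Proposition \ref{affine} and Lemma \ref{formal} give
\begin{equation}\label{power}
c\bigl(\pH^0(E^{*k})\bigr)\leq kn.
\end{equation}

\medskip
\textbf{(iii) The embedding.}
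Let $r=\dim H^0(A,W)$ and $\Delta=\Lambda^rW$. By Corollary \ref{det} we have $\Lambda^{r+1}W=0$, and $\Delta$ is a character of $G_K$ placed at a rational point of $A$. Convolution with $\Delta$ is therefore a translation followed by a twist by a character. In particular
\[ 0\to\Delta*W\to\Delta*E\to\Delta*V\to0\]
is an exact sequence of perverse sheaves. Consider the composite
\[ \phi:\Delta*E\longrightarrow\pH^0(W^{*r}*E)\longrightarrow\pH^0(E^{*(r+1)})\xrightarrow{\ \epsilon_{r+1}\ }\pH^0(E^{*(r+1)}).\]
Its restriction to $\Delta*W$ factors through $\Lambda^{r+1}W=0$. So it induces a morphism
\[ \bar\phi:\Delta*V\longrightarrow\pH^0(E^{*(r+1)}).\]
We claim that $\bar\phi$ is injective.

Let $\mathrm{pr}:\pH^0(E^{*(r+1)})\to\pH^0(E^{*r}*V)$ be induced by $E\to V$ on the last factor. We expand $\mathrm{pr}\circ\phi$ as a sum over $S_{r+1}$. A permutation which does not fix the last index moves a factor $W$ into the last position. Its term vanishes, because $W\to E\to V$ is zero. The remaining $r!$ permutations act on $\Delta$ through their sign. Since $\Delta*E\to\Delta*V$ is surjective, it follows that
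\[ \mathrm{pr}\circ\bar\phi=\frac1{r+1}\,\iota,\]
where $\iota$ is the natural map
\[ \Delta*V\longrightarrow\pH^0(W^{*r}*V)\longrightarrow\pH^0(E^{*r}*V).\]
The first arrow is a split injection. The second is obtained by replacing the factors $W$ by $E$ one at a time. At each step the cone is a convolution product of copies of $W$, $E$ and $V$, so it lies in $\pD^{\geq0}$, and the step is injective on $\pH^0$. Thus $\iota$ is injective, and so is $\bar\phi$.

\medskip
\textbf{(iv) Conclusion.}
By (\ref{power}) and Lemma \ref{formal} b) the sheaf $\Delta*V$ is bounded. Boundedness is invariant under translations and under twists by characters. Hence $V$ is bounded, and so is $\F=j^*V$.
\end{proof}

\begin{corollary}\label{abelian}
Every perverse sheaf of geometric origin on $A^\circ$ is bounded.
\end{corollary}

\begin{proof}
By Lemma \ref{basic}, each of its geometric constituents occurs in a standard sheaf defined over a finite extension $K'$. It therefore occurs in a simple subquotient $\cH$ of that sheaf over $K'$. The sheaf $\cH$ is geometrically semisimple. It is a subobject of a quotient of a standard sheaf, so it is bounded by Proposition \ref{quot}. We conclude by Lemma \ref{descent}.
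\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Proof of Theorem \ref{main} i)}
We have to show that $\F$ is bounded. The assertion on inertia invariants then follows from Lemma \ref{reps} c). By Lemma \ref{descent} it suffices to treat $\F=\pH^i(h_*\ql)$, where $h:X\to Y$ is projective and $X$ is smooth and connected.

Assume first that $Y=\ba^m$ with $m\geq1$. Choose an abelian variety $A$ of dimension $m$ and a finite surjective morphism $\pi:A\to\bp^m$, and set $A^\circ=\pi^{-1}(\ba^m)$. Let $X'$ be a projective resolution of an irreducible component of $X\times_{\ba^m}A^\circ$ which dominates $X$, and let $h':X'\to A^\circ$ be the induced morphism. The morphism $X'\to X$ is projective, surjective and generically finite. Hence $h_*\ql$ is a direct summand of $\pi_*h'_*\ql$. As $\pi$ is finite, $\F$ is a direct summand of $\pi_*\pH^i(h'_*\ql)$. This sheaf is bounded by Corollary \ref{abelian} and Lemma \ref{formal} c).

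If $Y$ is affine, choose a closed immersion into some $\ba^m$. The claim follows from the previous case and the equality in Lemma \ref{formal} c).

In general, embed $Y$ as a locally closed subscheme of $\bp^{m-1}$. Let $g:\tilde Y\to Y$ be the restriction of the $\mathbb G_m$-torsor $\ba^m\setminus\{0\}\to\bp^{m-1}$, and let $Y_1$ be the closure of $\tilde Y$ in $\ba^m$. By resolution of singularities, $X\times_Y\tilde Y\to\tilde Y$ is the restriction to $\tilde Y$ of a projective morphism $h_1:X_1\to Y_1$ with $X_1$ smooth. Then $g^*\F[1]$ is the restriction of $\pH^{i+1}(h_{1*}\ql)$ to the open subscheme $\tilde Y$. It is bounded by the affine case and Lemma \ref{formal} d). By Lemma \ref{formal} e), $\F$ is bounded. \qed

\subsection{Proof of Theorem \ref{main} ii)}
Let $h:X\to Y$ be the given morphism and $d=\dim X$. The relative hard Lefschetz theorem \cite[6.2.10]{bbd} and Deligne's criterion \cite{deligne68} give a decomposition over $K$
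\[ h_*\ql[d]\cong\bigoplus_k\cP_k[-k],\qquad \cP_k=\pH^k(h_*\ql[d]).\]
By Poincar\'e duality $\mathbb D\cP_k\cong\cP_{-k}(d)$. By part i) the constant
\[ C=\max_k\ \bigl(c(\cP_k)-d-k+1\bigr)\]
is finite. It depends only on $h$.

Let $f:T\to Y$ have relative dimension $e$, let $\iota:D\to T$ be the inclusion, and put $n=\dim D_X=d+e-1$. Set
\[ \cQ_k=f^*\cP_k[e],\qquad \cQ_k'=\iota^*\cQ_k[-1].\]
The sheaf $\cQ_k$ is perverse. The cycle class of $D$ defines a map $\iota^*\cQ_k\to\iota^!\cQ_k(1)[2]$. It is an isomorphism by proper base change and purity for the smooth divisor $D_X\subset T_X$. Now $\iota^*\cQ_k[-1]\in\pD^{\geq0}$ and $\iota^!\cQ_k[1]\in\pD^{\leq0}$, so $\cQ'_k$ is perverse as well. Up to shift, $\cQ_k$ and $\cQ'_k$ are direct summands of the direct images of the constant sheaves on $T_X$ and $D_X$. The hard Lefschetz theorem for the class of $D$ therefore holds for both.

Consider the restriction maps
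\[ \rho^a:H^a(T,\cQ_k)\to H^{a+1}(D,\cQ'_k).\]
Since $T\setminus D$ is affine, $\rho^a$ is bijective for $a<-1$. By hard Lefschetz on $D$ it is then surjective for $a\geq0$. So only $\rho^{-1}$ can have a cokernel. Comparing degrees we find that, for $i=n+k$,
\[ V^i=\coker(\rho^{-1})\subseteq H^0_c(T\setminus D,\cQ_k).\]
The morphism $T\setminus D\to Y$ is a test morphism, and hence
\begin{equation}\label{upper}
c(V^i)\leq e+c(\cP_k)\leq i+C.
\end{equation}

For the lower bound we dualize. The dual of $V^i$ is the twist by $\ql(n)$ of the kernel of the Gysin map in
\[ H^{-1}(T,\cQ_{-k})\to H^0(D,\cQ'_{-k})\to H^1(T,\cQ_{-k})(1).\]
The composite is bijective by hard Lefschetz on $T$, so the kernel of the second map is isomorphic to the cokernel of the first. This shows that $(V^i)^\vee\cong V^{2n-i}(n)$. Applying (\ref{upper}) to $V^{2n-i}$ we get
\[ c\bigl((V^i)^\vee\bigr)\leq(2n-i+C)-2n=-i+C.\]
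By Lemma \ref{reps} b) all centres of $V^i$ are $\geq i-C$. The assertion on the L-factor follows from (\ref{upper}) and Lemma \ref{reps} c). \qed

\section{Relation to the weight-monodromy conjecture}\label{rems}

We end by explaining what separates Theorem \ref{main} from statement a).

\subsection{The size of the constant}
The bound obtained in the proof of Proposition \ref{quot} is $(r+1)n$ minus the weight of the character $\Delta$. Here $r$ is the dimension of the cohomology of a twist of the kernel $\K$. For the external powers of a fixed presentation $\G\to\F$, this dimension grows exponentially. To remove the error by taking tensor powers, as Deligne does in \cite{weilii}, one would need an error which grows less than linearly with the exponent. Our argument does not provide this.

\subsection{The next cohomology group}
The restriction to the lowest cohomological degree in Theorem \ref{main} i) cannot be relaxed without proving the conjecture.

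\begin{prop}\label{next}
Assume that there is a constant $C$ such that
\[ c\bigl(H^{n+1}_c(U,\ql)\bigr)\leq n+C\]
for all $n$ and all smooth affine varieties $U$ over $K$ of pure dimension $n$. Then statement a) holds for all smooth projective varieties over $K$.
\end{prop}

\begin{proof}
By the weak and hard Lefschetz theorems it suffices to treat the primitive part $V\subseteq H^i(X,\ql)$, where $i=\dim X$. For $m\geq1$ let $T=X^m\times\bp^1$, with the product polarization, and let $n=mi+1$ be its dimension. Then $V^{\otimes m}$ is a direct summand of the primitive part of $H^{n-1}(T)$. Let $D\subset T$ be a smooth hyperplane section. The restriction $H^n(T)\to H^n(D)$ is surjective, so that
\[ H^{n+1}_c(T\setminus D)=\ker\bigl(H^{n+1}(T)\to H^{n+1}(D)\bigr)\cong H^{n-1}_{\mathrm{prim}}(T)(-1).\]
By Lemma \ref{reps} and the hypothesis, $m\,c(V)+2\leq mi+1+C$ for all $m$. Hence $c(V)\leq i$. Since $V^\vee\cong V(i)$, all centres of $V$ are equal to $i$.
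\end{proof}

\end{document}
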